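\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30mm, bottom=30mm, left=27mm, right=27mm]{geometry}
\usepackage{enumerate}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\rb}{\textnormal{rainbow-}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\title{The generalised rainbow Tur\'an problem for triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ex(n,C_s,\rb C_t)$ be the largest number of $s$-cycles in a properly edge-coloured $n$-vertex graph in which every $t$-cycle repeats a colour. B.~Janzer found its order of magnitude for $s\geq 4$. For $s=3$ and $t\in\{2k,2k+1\}$ it is $O(n^{1+1/k})$. Where this is not known to be tight, the best lower bound came from the graphs of Lazebnik, Ustimenko and Woldar, and had exponent $1+1/(\lfloor 3k/2\rfloor-1)$. We prove lower bounds with exponent $1+3/(\lceil 15k/4\rceil+2)$ for all $k$, and $1+1/\lfloor 4k/3\rfloor$ for even $k$. This improves the exponent for every open value of $t$ except $8$, $12$, $15$ and $19$. The same bounds hold for the maximal number of edges in a graph with no cycle of length at most $2k$, where they improve the Lazebnik--Ustimenko--Woldar bound for $k=8$ and for all $k\geq 10$.
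\end{abstract}

\section{Introduction}

For a family $\mathcal F$ of graphs, the Tur\'an number $\ex(n,\mathcal F)$ is the largest number of edges in an $n$-vertex graph containing no member of $\mathcal F$. Even for cycles its growth is poorly understood. We have $\ex(n,\{C_3,C_4,\dots,C_{2k+1}\})=O(n^{1+1/k})$, and the girth conjecture of Erd\H{o}s says that this is tight. For $k\geq 2$ this is known only when $k\in\{2,3,5\}$. See \cite{LW} for a recent survey.

Two variants of the Tur\'an number are relevant here. Alon and Shikhelman \cite{AS} studied the largest number $\ex(n,H,F)$ of copies of $H$ in an $F$-free graph on $n$ vertices. Keevash, Mubayi, Sudakov and Verstra\"ete \cite{KMSV} considered properly edge-coloured graphs, and forbade only the \emph{rainbow} copies of $F$, those in which no colour is repeated. Gerbner, M\'esz\'aros, Methuku and Palmer \cite{GMMP} combined the two. They wrote $\ex(n,H,\rb F)$ for the largest number of copies of $H$ in a properly edge-coloured $n$-vertex graph with no rainbow $F$.

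The main theorem of B.~Janzer \cite{BJ} gives the order of magnitude of $\ex(n,C_s,\rb C_t)$ for all $s\geq 4$ and $t\geq 3$. The following is known about the remaining case $s=3$. (Implied constants may depend on the cycle lengths.)

\begin{theorem}[B.~Janzer \cite{BJ}, O.~Janzer \cite{OJ}, Balogh, Delcourt, Heath, Li \cite{BDHL}]\label{thm_known}
Let $t\geq 4$ and $k=\lfloor t/2\rfloor$. Then
\[\Omega(\ex(n,\{C_4,C_6,\dots,C_{2k}\}))\leq \ex(n,C_3,\rb C_t)\leq O(n^{1+1/k}).\]
The upper bound is tight if $t\equiv 1,2\pmod 4$ or $k\in\{2,3,5\}$.
\end{theorem}

So the open values are $t=8,12,15,16,19,20,23,24,\dots$. For each of them, the best lower bound has come from the next theorem, which dates from 1995.

\begin{theorem}[Lazebnik, Ustimenko, Woldar \cite{LUW}]\label{thm_LUW}
For every $k\geq 2$,
\[\ex(n,\{C_3,C_4,\dots,C_{2k+1}\})=\Omega\big(n^{1+1/(\lfloor 3k/2\rfloor-1)}\big).\]
\end{theorem}

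Our main result is a polynomial improvement in all but four of the open cases. Put
\[
\alpha_k=\frac{3}{\lceil 15k/4\rceil+2}\quad\text{for odd $k$},\qquad
\alpha_k=\max\left\{\frac{3}{\lceil 15k/4\rceil+2},\ \frac1{\lfloor 4k/3\rfloor}\right\}\quad\text{for even $k$}.
\]

\begin{theorem}\label{thm_main}
If $t\geq 5$ and $k=\lfloor t/2\rfloor$, then
\[\ex(n,C_3,\rb C_t)\geq \ex(n,C_3,C_t)=\Omega(n^{1+\alpha_k}).\]
\end{theorem}

We have $\alpha_8=1/10$, and $\alpha_k\geq 12/(15k+11)>2/(3k-3)$ for $k\geq 10$. So the exponent is improved for $t=16$ and for every open $t\geq 20$. The table gives the value of $\alpha$ in the bounds $n^{1+\alpha}$.
\[
\begin{array}{l|ccccccc}
t & 16&20&23&24&27&28&t\to\infty\\\hline
\text{previous lower bound}&1/11&1/14&1/15&1/17&1/18&1/20&\sim 4/(3t)\\
\text{Theorem \ref{thm_main}}&1/10&1/13&3/44&3/47&1/17&1/18&\sim 8/(5t)\\
\text{upper bound}&1/8&1/10&1/11&1/12&1/13&1/14&\sim 2/t
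\end{array}
\]
The statement one would most like is $\ex(n,C_3,\rb C_t)=\Theta(n^{1+1/k})$ for every $t\geq4$, as conjectured for odd $t$ in \cite{BDHL}. We do not prove this, and we obtain no improvement for $t\in\{8,12,15,19\}$.

We prove Theorem \ref{thm_main} by improving Theorem \ref{thm_LUW} itself, for $k=8$ and for all $k\geq 10$.

\begin{theorem}\label{thm_girth}
For every $k\geq 2$ there are bipartite graphs with $n$ vertices, $\Omega(n^{1+\alpha_k})$ edges and no cycle of length at most $2k$.
\end{theorem}

There is a related problem in which the degree $d$ is fixed and the girth grows. There, Lubotzky, Phillips and Sarnak \cite{LPS} and Margulis \cite{Mar} obtained girth $(4/3-o(1))\log_{d-1}n$. Kadria and Roditty \cite[Lemma 5]{KR} quote a 2026 result, which they cite as [Dou26], giving explicit $d$-regular graphs of girth at least $\frac85\log_{d-1}n-C(d)$. The leading term of $\alpha_k$ corresponds to the same constant $8/5$, for which we claim no priority. We know that work only through the quotation, so we could not compare the constructions. As quoted, with $C(d)$ unspecified, it gives no bound for a fixed cycle length. In Theorem \ref{thm_girth} the girth is fixed and the degree tends to infinity, so every power of the degree in the number of vertices has to be accounted for.

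Our graphs are coset graphs built from unitary elements of a division algebra of degree $3$ or $4$. A short cycle gives such an element $\gamma\neq1$ which is congruent to $1$ to high order. The reduced norm of $1-\gamma$ is then a non-zero rational function with more zeros than poles, which is impossible. This adapts the congruence argument of \cite{LPS,Mar}. The algebras are those used by Cartwright and Steger \cite{CS} and by Lubotzky, Samuels and Vishne \cite{LSV}. Our generators are modelled on the $(q+1)$-regular and $(q^3+1)$-regular Bruhat--Tits trees of unitary groups in three and four variables \cite{Tits}. Quotients of the biregular tree of a unitary group in three variables were studied in \cite{BFG,EFMP}, in the first case using division algebras. The proofs below need no theory of buildings.

\section{Forbidden short cycles}\label{sec_graphs}

In this section we reduce Theorem \ref{thm_girth} to finding suitable elements of a skew polynomial ring. Throughout, $q$ is a prime power, $e\in\{3,4\}$ and $K=\FF_{q^e}$. For $a\in K$ we write $a_i=a^{q^i}$ and $\Tr(a)=a_0+\dots+a_{e-1}$.

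\subsection{Skew polynomials}

Let $R$ be the ring of finite sums of terms $a\tau^i$, with $a\in K$ and $i\in\mathbb Z$, multiplied by the rule $\tau a=a^q\tau$. The element $z=\tau^e$ is central, and we put $Z=\FF_q[z,z^{-1}]$. The rule $(a\tau^i)^*=\tau^{-i}a$ extends additively to an involution of $R$, with $(xy)^*=y^*x^*$ and $z^*=z^{-1}$. There is a ring homomorphism $\rho:R\to M_e(K[z,z^{-1}])$ given by
\[\rho(a)=\operatorname{diag}(a_0,\dots,a_{e-1}),\qquad \rho(\tau)=\begin{pmatrix}0&I_{e-1}\\ z&0\end{pmatrix}.\]
We write $N(x)=\det\rho(x)$; this is the reduced norm.

Let $D=\{x/f:x\in R,\ f\in Z\setminus\{0\}\}$. The maps $*$, $\rho$ and $N$ extend to $D$. By expanding $1/f$ as a Laurent series in $z$, we may view each $x\in D$ as a Laurent series in $\tau$. Let $\ord(x)$ be the lowest exponent in this series, so that $\ord(xy)=\ord(x)+\ord(y)$. The following facts are standard, and we include the short proofs.

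\begin{lemma}\label{lem_basic}
\leavevmode
\begin{enumerate}[(i)]
\item For $x\in D$, the matrix $\rho(x^*)$ is obtained from $\rho(x)$ by transposing and replacing $z$ by $z^{-1}$.
\item If $x\in D$ has $\ord(x)\geq0$ and constant term $c$, then at $z=0$ the matrix $\rho(x)$ is triangular with diagonal $c_0,\dots,c_{e-1}$.
\item If $x\in D$ is non-zero, then $N(x)$ is non-zero and has order $\ord(x)$ at $z=0$. If also $x\in R$, then the highest exponent of $z$ in $N(x)$ is the highest exponent of $\tau$ in $x$.
\item $D$ is a division ring. For non-zero $x\in R$ we have $N(x)\in Z$ and $N(x)x^{-1}\in R$.
\item Every non-zero right ideal of $R$ equals $gR$ for some polynomial $g$ in $\tau$ with non-zero constant term. For every such $g$, the index of $gR$ in $R$ is $|K|^{\deg g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to check (i) for $x\in K$ and $x=\tau$, where it is clear. Part (ii) holds because $\rho(\tau)$ is strictly upper triangular at $z=0$. The first statement of (iii) follows from (ii) and $N(\tau)=\pm z$. The second follows by applying the first to $x^*$. In particular, $\rho$ is injective.

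For (iv), raise all the coefficients in the entries of $\rho(x)$ to the power $q$. The result is the conjugate matrix $\rho(\tau x\tau^{-1})$. So the characteristic polynomial of $\rho(x)$ has coefficients in $Z$. By the Cayley--Hamilton theorem there is $y\in R$ with $xy=yx=N(x)$, which gives (iv).

For (v), let $g$ be a polynomial of degree $d$ with non-zero constant term. By cancelling highest and lowest terms, we see that each coset of $gR$ contains exactly one polynomial of degree less than $d$. This gives the index. It also shows that a non-zero right ideal is generated by a non-zero polynomial of least degree in it.
\end{proof}

\subsection{Graphs from free systems}

Let $U$ be a subgroup of $K^\times$, and let $\cG\subseteq R\setminus\{0\}$ be a non-empty set with $U\cG U=\cG$. A \emph{reduced product of length $j\geq1$} is a product
\begin{equation}\label{eq_word}
\gamma=g_1f_1^{-1}g_2f_2^{-1}\cdots g_jf_j^{-1}\qquad(g_i,f_i\in\cG)
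\end{equation}
in which $g_if_i^{-1}\notin U$ for all $i\leq j$ and $f_i^{-1}g_{i+1}\notin U$ for all $i<j$. Given $P\in\FF_q[z]$ with $P(0)\neq0$, we call $(\cG,U)$ a \emph{free system of norm $P$} if the following hold.
\begin{enumerate}[(F1)]
\item $N(g)=P$ for all $g\in\cG$.
\item There is a non-zero $h\in R$ such that $g^*hg$ is the same for all $g\in\cG$.
\item No reduced product is equal to $1$.
\end{enumerate}
By (F1) and Lemma \ref{lem_basic}(iii), the elements of $\cG$ are polynomials in $\tau$ of degree $\deg P$, so $\cG$ is finite. Also $N(u)=1$ for all $u\in U$.

\begin{proposition}\label{prop_graph}
Let $(\cG,U)$ be a free system of norm $P$, and let $k,r$ be positive integers. Suppose that either $k\deg P<2r$, or else $e=3$, $P=1-z$ and $k=2r$. Then there is a bipartite graph with average degree $|\cG|/|U|$, at most $4q^{er-\lceil r/e\rceil}/|U|$ vertices, and no cycle of length at most $2k$.
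\end{proposition}

\begin{proof}
Let $\Gamma=\{x\in D:N(x)=1\}$, and for $i\geq1$ let $\Gamma_i=\{x\in\Gamma:\ord(x-1)\geq i\}$. These are normal subgroups of $D^\times$. We first bound $|\Gamma:\Gamma_r|$.

By Lemma \ref{lem_basic}, each $x\in\Gamma$ has $\ord(x)=0$, and its constant term $c$ satisfies $c_0\cdots c_{e-1}=1$. So $|\Gamma:\Gamma_1|\leq(q^e-1)/(q-1)\leq 2q^{e-1}$. For $i\geq1$, the map $1+c\tau^i+\cdots\mapsto c$ embeds $\Gamma_i/\Gamma_{i+1}$ in the additive group of $K$. If $i=em$, then Lemma \ref{lem_basic}(ii) gives
\[1=N(1+c\tau^i+\cdots)\equiv 1+\Tr(c)z^m\pmod{z^{m+1}},\]
so $\Tr(c)=0$. Thus $|\Gamma_i:\Gamma_{i+1}|$ is at most $q^e$, and at most $q^{e-1}$ when $e$ divides $i$. Multiplying these bounds, we get $|\Gamma:\Gamma_r|\leq 2q^{er-\lceil r/e\rceil}$. Since $U\cap\Gamma_r=\{1\}$, the subgroup $H=\Gamma_rU$ of $\Gamma$ satisfies
\begin{equation}\label{eq_index}
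|\Gamma:H|\leq 2q^{er-\lceil r/e\rceil}/|U|.
\end{equation}

\subparagraph{Claim.} No reduced product of length $j\leq k$ lies in $H$.

\subparagraph{Proof of Claim.} Suppose that the reduced product \eqref{eq_word} lies in $H$. Replacing $f_j$ by $uf_j$ with $u\in U$ keeps the product reduced, so we may assume that $\gamma\in\Gamma_r$. By (F3) we have $\gamma\neq1$. So by Lemma \ref{lem_basic}(iii),
\[F(z)=N(1-\gamma)\]
is a non-zero rational function with a zero of order at least $r$ at $z=0$. By (F2), each factor $\eta=g_if_i^{-1}$ satisfies $\eta^*h\eta=h$. Hence so does $\gamma$, that is, $\gamma^*=h\gamma^{-1}h^{-1}$. It follows that
\[F(z^{-1})=N(1-\gamma^*)=N(1-\gamma^{-1})=(-1)^eF(z).\]
So $F$ also has a zero of order at least $r$ at infinity.

To bound the poles, let $X$ be a variable. Take the block diagonal matrix with blocks $\rho(f_1),\dots,\rho(f_{j-1}),X\rho(f_j)$, and for each $i$ subtract $\rho(g_{i+1})$ from the block in position $(i,i+1)$, with indices mod $j$. The resulting matrix has entries in $K[z,X]$. Put $A_i=\rho(f_i^{-1}g_{i+1})$. Factoring $\rho(f_i)$ out of the $i$th block row and using block elimination, we find that its determinant is
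\[P^j\det(XI-A_jA_1\cdots A_{j-1}).\]
As $A_jA_1\cdots A_{j-1}=\rho(f_j^{-1}\gamma f_j)$, we deduce that
\begin{equation}\label{eq_poles}
P^j\det(XI-\rho(\gamma))\in K[z,X].
\end{equation}
Setting $X=1$, we see that $P^jF$ is a non-zero polynomial. It is divisible by $z^r$ and has degree at most $j\deg P-r$. Hence $j\deg P\geq 2r$, which is a contradiction if $k\deg P<2r$.

Now suppose that $e=3$, $P=1-z$ and $k=2r$. Then we must have $j=2r$ and $P^jF=cz^r$ for a constant $c\neq0$. In other words, $(z-2+z^{-1})^rF=c$. Let $\theta(z)=\tr\rho(\gamma)$. Since $\rho(\gamma)$ is a $3\times3$ matrix of determinant $1$, and $\gamma^{-1}$ is conjugate to $\gamma^*$, we have
\[F=\tr\rho(\gamma^{-1})-\tr\rho(\gamma)=\theta(z^{-1})-\theta(z).\]
By \eqref{eq_poles}, $p(z)=(z-2+z^{-1})^r\theta(z)$ is a Laurent polynomial. But then $c=p(z^{-1})-p(z)$ has constant term zero. This contradiction proves the Claim.\medskip

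We now define the graph. One vertex class consists of the cosets $xH$ with $N(x)=1$, and the other of the cosets $yH$ with $N(y)=P$. Each class has $|\Gamma:H|$ elements, so \eqref{eq_index} gives the bound on the number of vertices. Join $xH$ to $xgH$ for all $x\in\Gamma$ and $g\in\cG$. As $\Gamma_r$ is normal and $U\cG U=\cG$, we have $H\cG H=\cG H=H\cG$. So, for any choice of representatives, the neighbours of $xH$ are the cosets $xgH$ and the neighbours of $yH$ are the cosets $yg^{-1}H$, with $g\in\cG$.

Suppose that $gH=fH$ with $g,f\in\cG$. Then $g(fu)^{-1}\in\Gamma_r$ for some $u\in U$. By the Claim with $j=1$, this element lies in $U$, so it equals $1$. Thus $gH=fH$ if and only if $gU=fU$, and every vertex in the first class has degree $|\cG|/|U|$.

Finally, suppose that there is a cycle of length $2j\leq 2k$. We can list its vertices as $x_0H,y_1H,x_1H,\dots,y_jH,x_jH=x_0H$, where $y_i=x_{i-1}g_i$ and $x_i=y_if_i^{-1}$ with $g_i,f_i\in\cG$. Since $x_{i-1}H\neq x_iH$ and $y_iH\neq y_{i+1}H$, the product \eqref{eq_word} is reduced. It equals $x_0^{-1}x_j\in H$, contradicting the Claim.
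\end{proof}

\section{Constructing free systems}\label{sec_systems}

In this section we prove the following two lemmas.

\begin{lemma}\label{lem_three}
If $e=3$, then there is a free system of norm $1-z$ with $|U|=1$ and $|\cG|=q+1$.
\end{lemma}

\begin{lemma}\label{lem_four}
If $e=4$ and $q$ is odd, then there is a free system whose norm has degree $2$, with $|U|=q+1$ and $|\cG|/|U|\geq (q^3+1)/4$.
\end{lemma}

In both cases we verify (F3) in the same way. Each factor $gf^{-1}$ has a simple pole with a residue of rank one, and we show that the product of these residues is non-zero. This uses the fact that two distinct isotropic lines in a non-degenerate $3$-dimensional symmetric or Hermitian space are never orthogonal. (Otherwise they would span a plane contained in its own orthogonal complement, which has dimension $1$.) Here a line means a subspace of dimension~$1$.

\subsection{Degree three}

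\begin{proof}[Proof of Lemma \ref{lem_three}]
The symmetric form $\Tr(vw)$ on the $\FF_q$-space $K$ is non-degenerate. The set $Y=\{v\in K^\times:\Tr(v^2)=0\}$ consists of the non-zero vectors of $q+1$ lines. Indeed, it is a non-degenerate conic if $q$ is odd, and it is given by $\Tr(v)=0$ if $q$ is even. For $v\in Y$ put
\[g(v)=\frac{v_1}{v_0}-\frac{v_0}{v_1}\,\tau=v_0v_1(1-\tau)v^{-2}.\]
We have $g(v)=g(w)$ if and only if $w/v\in\FF_q$. So $\cG=\{g(v):v\in Y\}$ has $q+1$ elements. Let $U=\{1\}$.

Since $N(a+b\tau)=a_0a_1a_2+b_0b_1b_2z$, we have $N(g(v))=1-z$, which is (F1). Also
\[g(v)^*g(v)=\frac{v_1^2+v_2^2}{v_0^2}-\tau-\tau^{-1}=-1-\tau-\tau^{-1},\]
so (F2) holds with $h=1$.

For (F3), let $R$ act $\FF_q$-linearly on $K$, with $a\in K$ acting by multiplication and $\tau$ by $y\mapsto y^q$. Then $1-z$ acts as zero. Let $v,w\in Y$ with $w/v\notin\FF_q$. As $(1-\tau)(1+\tau+\tau^2)=1-z$, we have
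\[(1-z)g(v)g(w)^{-1}=g(v)\,w^2(1+\tau+\tau^2)(w_0w_1)^{-1}\in R.\]
This element acts on $K$ by
\[y\mapsto \Tr\Big(\frac{y}{w_0w_1}\Big)\frac{\lambda}{v_0v_1},\qquad\text{where }\lambda=v_1^2w_0^2-v_0^2w_1^2.\]
Substituting $v_2^2=-v_0^2-v_1^2$ and $w_2^2=-w_0^2-w_1^2$ in $\lambda^q=v_2^2w_1^2-v_1^2w_2^2$ gives $\lambda^q=\lambda$, so $\lambda\in\FF_q$. If $\lambda=0$ then $(w/v)^2\in\FF_q$, and hence $w/v\in\FF_q$ because $K$ has degree $3$. So $\lambda\neq0$. Since $v_0v_1v_2$ and $w_0w_1w_2$ lie in $\FF_q$, the map above is a non-zero $\FF_q$-multiple of
\[y\mapsto\Tr(w_2y)\,v_2.\]

Let $\gamma$ be a reduced product of length $j$. If $g(v)g(w)^{-1}$ and $g(v')g(w')^{-1}$ are consecutive factors, then $w$ and $v'$ span distinct isotropic lines, so $\Tr(w_2v_2')=\Tr(wv')\neq0$. Hence the composition of the $j$ maps of rank one is non-zero. So $(1-z)^j\gamma$ does not act as zero, and $\gamma\neq1$.
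\end{proof}

\subsection{Degree four}

In this subsection $e=4$ and $q$ is odd. Let $U=\{u\in K:u^{q+1}=1\}$. For $a\in K^\times$ put
\[h(a)=a\tau-\tau^{-1}a,\qquad \chi(a)=\frac{a_0a_2}{a_1a_3}=a^{-(q^4-1)/(q+1)}.\]
Then $\chi$ is a homomorphism from $K^\times$ onto $U$, and its kernel consists of the $(q+1)$th powers. We have
\begin{equation}\label{eq_scale}
h(a)^*=-h(a),\qquad b\,h(a)\,b=h(ab^{q+1})\quad(b\in K^\times),
\end{equation}
and
\begin{equation}\label{eq_norm}
N(h(a))=\det\begin{pmatrix}0&a_0&0&-a_3z^{-1}\\-a_0&0&a_1&0\\0&-a_1&0&a_2\\a_3z&0&-a_2&0\end{pmatrix}
=-a_0a_1a_2a_3\big(z+z^{-1}-\chi(a)-\chi(a)^{-1}\big).
\end{equation}

Fix $a\in K^\times$ such that $\zeta=\chi(a)$ is not $\pm1$, and put
\[h=h(a),\qquad Q=z+z^{-1}-\zeta-\zeta^{-1}.\]
Since $\zeta^q=\zeta^{-1}\neq\zeta$, the polynomial $zQ$ is an irreducible quadratic over $\FF_q$. So $L=Z/QZ$ is a field with $q^2$ elements. As $Q^*=Q$, the involution $*$ passes to $R/QR$, and it acts non-trivially on $L$. We write $\bar x$ for the image of $x\in R$ in $R/QR$.

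\begin{lemma}\label{lem_reduction}
We can identify $R/QR$ with $\End_L(V)$, where $V$ is a $4$-dimensional $L$-space with a non-degenerate Hermitian form $\langle\cdot,\cdot\rangle$, so that $*$ is the adjoint. Moreover, the following hold for $x\in R$.
\begin{enumerate}[(i)]
\item The map $\bar x$ is singular if and only if $Q$ divides $N(x)$.
\item If $N(x)$ is $Q^m$ times a unit of $Z$, then $\dim\ker\bar x\leq m$. If equality holds, then $Qx^{-1}\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $L$ in $K$ by $z\mapsto\zeta$. Evaluating $\rho$ at $z=\zeta$ gives a homomorphism of $K$-algebras $(R/QR)\otimes_LK\to M_4(K)$. By the linear independence of field automorphisms, the matrices $\rho(b)$ with $b\in K$ span the diagonal matrices over $K$. Their products with powers of $\rho(\tau)$ then span $M_4(K)$. Both algebras have dimension $16$, so the map is an isomorphism. Hence $R/QR$ is central simple over the finite field $L$, and by Wedderburn's theorems it is isomorphic to $\End_L(V)$ with $\dim V=4$. Every involution of $\End_L(V)$ which is non-trivial on $L$ is the adjoint for a non-degenerate Hermitian form \cite[Theorem 4.2]{KMRT}.

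An isomorphism of matrix algebras preserves rank, so $\bar x$ has the same rank as $\rho(x)$ has at $z=\zeta$. This gives (i). For (ii), take the Smith normal form of $\rho(x)$ over the local ring of $K[z]$ at $\zeta$, whose maximal ideal is generated by $Q$. Its diagonal entries are powers of $Q$ with product $Q^m$, and exactly $\dim\ker\bar x$ of them differ from $1$. So $\dim\ker\bar x\leq m$. If equality holds, then each entry is $1$ or $Q$, so $Q\rho(x)^{-1}$ has no pole at $\zeta$. Therefore, if $i\geq2$ and $y=Q^ix^{-1}\in R$, then $\bar y=0$ and so $Q^{i-1}x^{-1}\in R$. Since $Q^mx^{-1}\in R$ by Lemma \ref{lem_basic}(iv), we get $Qx^{-1}\in R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_four}]
By \eqref{eq_norm} and Lemma \ref{lem_reduction}, $V_0=\ker\bar h$ has dimension $1$. The form
\[B(v,w)=\langle v,\bar hw\rangle\]
is skew-Hermitian with radical $V_0$. After multiplication by a scalar it becomes a non-degenerate Hermitian form on the $3$-dimensional space $V/V_0$, so that space has $q^3+1$ isotropic lines. For each isotropic line $\ell$, let $W_\ell\subseteq V$ be the preimage of $\ell^\perp$. These are exactly the hyperplanes of $V$ on which $B$ has rank $1$. Indeed, $B$ has rank $3$ on a hyperplane not containing $V_0$, and a plane in $V/V_0$ has rank $1$ if its orthogonal complement is isotropic and rank $2$ otherwise.

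We first associate an element of $R$ with each $\ell$. The right ideal
\[I_\ell=\{x\in R:\bar xV\subseteq W_\ell\}\]
has index $|L|^4=|K|^2$. By Lemma \ref{lem_basic}(v), $I_\ell=gR$ for a polynomial $g$ of degree $2$ with non-zero constant term. Then $\bar gV=W_\ell$. So the quadratic polynomial $N(g)$ is divisible by $Q$, that is, $N(g)=czQ$ for some $c\in\FF_q^\times$. The element $S=g^*hg$ satisfies
\begin{equation}\label{eq_S}
S^*=-S,\qquad N(S)=c^2Q^2N(h),\qquad \operatorname{rank}\bar S=1,
\end{equation}
the last because $\langle v,\bar Sw\rangle=B(\bar gv,\bar gw)$. By Lemma \ref{lem_reduction}(ii) with $m=3$, we have $QS^{-1}\in R$.

The norm of $QS^{-1}$ is a constant multiple of $Q$. So by Lemma \ref{lem_basic}(iii), its lowest and highest exponents are $-1$ and $1$. As $*$ changes its sign and $q$ is odd, it equals $h(a')$ for some $a'\in K^\times$. By \eqref{eq_norm}, $\chi(a')=\zeta^{\pm1}$. If we replace $g$ by $gb$ with $b\in K^\times$, then by \eqref{eq_scale} we replace $a'$ by $a'b^{-(q+1)}$. We may therefore choose $g$ so that $a'\in\{a,a^{-1}\}$. This leaves two possibilities for $S$, and by \eqref{eq_S} each of them determines $c$ up to sign.

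So some pair $(S,c)$ occurs for at least $(q^3+1)/4$ lines $\ell$. Fix this pair, and let
\[\cG=\{g\in R: g^*hg=S,\ N(g)=czQ\}.\]
Conditions (F1) and (F2) hold by definition. For $b\in K^\times$, each of the equations $bhb=h$ and $bSb=S$ is equivalent to $b\in U$, by \eqref{eq_scale}. Also $N(u)=u^{(q+1)(q^2+1)}=1$ for $u\in U$. Hence $U\cG U=\cG$.

If $g\in\cG$, then $\bar gV$ is a hyperplane on which $B$ has rank $1$. So it is $W_\ell$ for a unique line $\ell=\ell(g)$, and comparing indices gives $gR=I_{\ell(g)}$. If $\ell(g)=\ell(f)$, then $b=f^{-1}g$ lies in $R$ and has norm $1$, so $b\in K^\times$ by Lemma \ref{lem_basic}(iii). As $bSb=S$, we get $b\in U$. The converse is clear, so for $f,g\in\cG$ we have
\begin{equation}\label{eq_lines}
\ell(g)=\ell(f)\iff f^{-1}g\in U.
\end{equation}
In particular $|\cG|/|U|\geq(q^3+1)/4$. It remains to prove (F3).

\subparagraph{Claim.} Let $g,f\in\cG$ with $\eta=gf^{-1}\notin U$. Then $x=Q\eta$ lies in $R$, the kernel of $\bar x$ is $W_{\ell(f)}$, and the image of $\bar x$ projects onto $\ell(g)$ in $V/V_0$.

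\subparagraph{Proof of Claim.} We have $x\in R$ by Lemma \ref{lem_basic}(iv). Since $xf=Qg$, the map $\bar x$ vanishes on $W_{\ell(f)}$. Since
\[g^*hx=QSf^{-1}=Qf^*h,\]
the image of $\bar x$ is $B$-orthogonal to $\bar gV=W_{\ell(g)}$, so it projects into $\ell(g)$. Thus we only need to show that $\bar h\bar x\neq0$.

Suppose that $\bar h\bar x=0$, so that $y=h\eta$ lies in $R$. Let $T=Qh^{-1}$, which lies in $R$ by Lemma \ref{lem_basic}(iv). We have $T^*=-T$ and $\bar h\bar T=0$, so $\langle v,\bar Tw\rangle$ is a skew-Hermitian form of rank at most $1$. Every isotropic vector of such a form lies in its radical, which is $\ker\bar T$. Now $\eta^*h\eta=h$ gives
\[y^*Ty=-Q\eta^*h\eta=-Qh.\]
So every vector in $\bar yV$ is isotropic for this form, and $\bar T\bar y=0$. As $Ty=Q\eta$, this means that $\eta\in R$. But $N(\eta)=1$, so $\eta\in K^\times$, and then $\eta h\eta=h$ gives $\eta\in U$. This contradiction proves the Claim.\medskip

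Let $\gamma$ be a reduced product as in \eqref{eq_word}, and put $x_i=Qg_if_i^{-1}$. By the Claim, each $\bar x_i$ has rank $1$. By \eqref{eq_lines}, the isotropic lines $\ell(f_i)$ and $\ell(g_{i+1})$ are distinct, and hence not orthogonal. So the image of $\bar x_{i+1}$ is not contained in the kernel of $\bar x_i$. It follows that $\bar x_1\cdots\bar x_j\neq0$. Thus $Q^j\gamma\notin QR$, and $\gamma\neq1$.
\end{proof}

\section{Deducing Theorem \ref{thm_main} and Theorem \ref{thm_girth}}

\begin{proof}[Proof of Theorem \ref{thm_girth}]
Let $q$ be an odd prime. Apply Proposition \ref{prop_graph} to the system of Lemma \ref{lem_four}, with $r=k+1$. We get a bipartite graph with no cycle of length at most $2k$, average degree at least $q^3/4$, and at most $4q^M$ vertices, where
\[M=4(k+1)-\lceil(k+1)/4\rceil-1=\lceil15k/4\rceil+2.\]
For large $n$, Bertrand's postulate gives an odd prime $q=\Theta(n^{1/M})$ with $4q^M\leq n$. Take as many disjoint copies of the graph as fit on $n$ vertices. They cover at least $n/2$ vertices, so they have $\Omega(nq^3)=\Omega(n^{1+3/M})$ edges.

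If $k$ is even, we may instead use the system of Lemma \ref{lem_three}, with $r=k/2$. The graph then has average degree $q+1$ and at most $4q^{M'}$ vertices, where $M'=3r-\lceil r/3\rceil=\lfloor4k/3\rfloor$. In the same way we obtain $\Omega(n^{1+1/M'})$ edges.
\end{proof}

To pass from edges to triangles we use the known doubling construction behind the lower bound in Theorem \ref{thm_known} (see \cite{GL,GS}).

\begin{proof}[Proof of Theorem \ref{thm_main}]
The first inequality holds because a $C_t$-free graph has no rainbow $C_t$ in any proper colouring. Let $G$ be a graph on $\lfloor n/2\rfloor$ vertices given by Theorem \ref{thm_girth}, with vertex classes $X$ and $Y$. For each $x\in X$ add a new vertex $x'$, joined to $x$ and to all neighbours of $x$ in $G$. The new graph has at most $n$ vertices, and each edge $xy$ of $G$ gives a triangle $xx'y$. So it suffices to show that the new graph has no $C_t$.

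Consider any cycle of length at most $2k+1$ in it. Identifying each $x'$ with $x$ turns the cycle into a closed walk in $G$ of length at most $2k+1$, which visits each vertex of $Y$ at most once. Since $G$ has no cycle of length at most $2k+1$, the edges of this walk form a tree. A closed walk in a tree uses each of its edges at least twice, so every vertex of $Y$ in the tree is a leaf. Hence the tree has only one vertex in $X$. So the cycle has at most two vertices outside the independent set $Y$, and its length is at most $4<t$.
\end{proof}

\end{document}
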